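\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\circl}{\mathbb{S}^1}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\eg}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Random matings of trees and critical percolation\\ are topologically rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the conformal structure of the Brownian sphere is determined by its two laminations, known only up to a homeomorphism of the circle. The same holds for the mating of trees associated with space-filling SLE$_\kappa$, for every $\kappa>4$. Likewise, every homeomorphism between two typical samples of the scaling limit of critical percolation is conformal. These are random analogues of Mostow rigidity, and they follow from a new criterion for quasiconformality.
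\end{abstract}

\section{Introduction}

Le Gall and Paulin \cite{LP} proved that scaling limits of uniform $2k$-angulations are topological spheres. They described the limit as the gluing, or \emph{mating}, of two random trees, each encoded by a geodesic lamination of the disk. The sphere-filling curves of Cannon and Thurston \cite{CT} arise from a pair of laminations in the same way. In their setting the laminations determine more than a topological sphere. By Mostow rigidity \cite{Mo}, and more generally by the ending lamination theorem \cite{BCM}, they also determine its conformal structure. The aim of this paper is to prove the same statement for random matings, where there is no group action to exploit. Our method applies to critical percolation as well.

We consider three models. Throughout, conformal maps, quasiconformal maps, M\"obius transformations and similarities are allowed to reverse orientation.

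\smallskip
\emph{The Brownian sphere.} For a continuous function $g:\circl\to\RR$, write $s\sim_g t$ if $g(s)=g(t)$ and $g\geq g(s)$ on one of the two arcs between $s$ and $t$. The quotient $\T_g=\circl/\!\sim_g$ is a real tree. The lamination of $g$ is obtained by joining equivalent points by hyperbolic lines. Let $\eg$ be a normalized Brownian excursion and let $Z$ be the head of the Brownian snake driven by $\eg$, both viewed as functions on $\circl$. The Brownian sphere is the scaling limit of uniform quadrangulations \cite{LG3,Mi}. As a topological space, it is the quotient of $\circl$ by the relation generated by $\sim_\eg$ and $\sim_Z$ \cite{LG1,LP}. Miller and Sheffield \cite{MS12} identified it with the $\sqrt{8/3}$-Liouville quantum gravity sphere, and this provides its conformal embedding onto the Riemann sphere $\wh\CC$. Let $p:\circl\to\wh\CC$ be the quotient map followed by the embedding. A sample of this model is a triple $(\eg,Z,p)$.

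\smallskip
\emph{Space-filling SLE.} For $\kappa>4$, let $\eta$ be the whole-plane space-filling SLE$_\kappa$ from $\infty$ to $\infty$ \cite{IG4,DMS}. We regard it as a continuous surjection from $\circl=\RR\cup\{\infty\}$ onto $\wh\CC$. For $\kappa=8$ it is the scaling limit of the Peano curve of the uniform spanning tree.

\smallskip
\emph{Percolation.} Let $\Gamma$ be the scaling limit of the set of all interfaces of critical site percolation on the triangular lattice \cite{CN}, that is, the nested whole-plane CLE$_6$. Its elements are closed curves, considered up to reparametrization, which we call loops.

\begin{theorem}\label{main}
In each of these models, and for each $\kappa>4$ in the second one, a null set of samples can be discarded so that the following holds for all pairs of remaining samples.
\begin{enumerate}
\item[\rm(i)] Let $(\eg,Z,p)$ and $(\eg',Z',p')$ be Brownian spheres. If a homeomorphism $\psi$ of $\circl$ carries $\sim_\eg$ to $\sim_{\eg'}$ and $\sim_Z$ to $\sim_{Z'}$, then $p'\circ\psi=\varphi\circ p$ for a M\"obius transformation $\varphi$.
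\item[\rm(ii)] Let $\eta$ and $\eta'$ be space-filling SLE curves with parameters $\kappa$ and $\kappa'$. If a homeomorphism $\psi$ of $\circl$ satisfies
$$\eta(s)=\eta(t)\iff\eta'(\psi(s))=\eta'(\psi(t)),$$
then $\kappa=\kappa'$ and $\eta'\circ\psi=\varphi\circ\eta$ for a M\"obius transformation $\varphi$.
\item[\rm(iii)] Let $\Gamma$ and $\Gamma'$ be percolation samples. Every homeomorphism of $\CC$ that maps the set of loops $\Gamma$ onto $\Gamma'$ is a similarity.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark.} The homeomorphisms are not assumed to have any regularity, or to preserve any length or measure. The null set is removed once and for all, so the theorem applies under every coupling of the two samples. It also has a local form, Theorem \ref{local}. The information lies in the gluing: the Brownian tree has a deterministic homeomorphism type \cite{CH}, and so does the Brownian sphere \cite{LP}.

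\medskip
Part (ii) is a statement about matings because of the theorem of Duplantier, Miller and Sheffield \cite{DMS}. Parametrize $\eta$ by the area measure of an independent $\gamma$-quantum cone, with $\gamma=4/\sqrt\kappa$. The left and right boundary lengths then form a two-sided planar Brownian motion $(L,R)$ with correlation $-\cos(4\pi/\kappa)$ (see \cite{GHMS} for $\kappa>8$). The relation $\eta(s)=\eta(t)$ is the equivalence relation generated by $\sim_L$ and $\sim_R$, where $s\sim_Lt$ means $L_s=L_t=\min_{[s,t]}L$.

\begin{corollary}\label{mating}
Let $(L,R,\eta)$ and $(L',R',\eta')$ be two such triples, coupled in any way. Almost surely on the event that a homeomorphism of $\RR$ carries $\sim_L$ to $\sim_{L'}$ and $\sim_R$ to $\sim_{R'}$, the two correlations are equal, and $\eta'$ is the image of $\eta$ under a similarity, up to reparametrization.
\end{corollary}

Nothing more can be recovered here. Resampling the quantum cone while keeping $\eta$ changes the lengths and the areas, but changes the gluing only by a homeomorphism of the time axis.

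The proof has the same two stages as Mostow's. We first show that a homeomorphism $\varphi$ between two samples is quasiconformal. Around every point, each sample is well behaved at most scales. The difficulty is that $\varphi$ might send the good scales of one sample to the bad scales of the other. We avoid comparing scales through $\varphi$ by working with the distance
$$\max\big(|x-y|,\ \lambda^{-1}|\varphi(x)-\varphi(y)|\big).$$
A ball of radius $r$ for this distance involves the scale $r$ of the first sample and the scale $\lambda r$ of the second, whatever $\varphi$ may be. This gives an area estimate for each $\lambda$, and optimizing in $\lambda$ yields quasiconformality. In the second stage we zoom in at a point of differentiability, and the ergodic theorem forces the differential to be a similarity.

Earlier results on the determination of these conformal structures use metric or measure data. That the process $(L,R)$ determines $\eta$ is one of the main theorems of \cite{DMS}. That the Brownian sphere, as a metric measure space, determines its embedding is the main theorem of \cite{MS3}, made explicit in \cite{GMS2}. These results correspond to the case $\psi={\rm id}$ of Theorem \ref{main}. The uniqueness theorems for conformal welding in \cite{MMQ,KMS} concern homeomorphisms that are already conformal off a curve. Miller and Tian \cite{MT} study rigidity for maps that are quasisymmetric in the Brownian metric. The closest purely topological result that we know is due to Yearwood \cite{Ye}. It states that two \emph{independent} SLE$_\kappa$ curves with $\kappa>4$ are almost surely not homeomorphic, so that the homeomorphism type is random. For space-filling curves, Theorem \ref{main} identifies this type completely. The mating defined by the geodesic tree of Liouville quantum gravity is studied by Calegari and Gwynne \cite{CG}.

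The covering argument of Section 2 descends from the metric criteria for quasiconformality of Heinonen and Koskela \cite{HK} and Ntalampekos \cite{Nt}. Those criteria ask for sets that are round both in the source and in the target, whereas ours needs a set of large area on one side only. The use of good scales around every point follows \cite{MMQ,KMS}.

We leave two questions open. We do not know whether the laminations in (i) also determine the Brownian metric. We expect (iii) to hold for the nested CLE$_\kappa$ with any $\kappa\in(4,8)$, but we prove it only for $\kappa=6$.

Section 2 is deterministic, and proves a rigidity result for families of compact subsets of the plane. Section 3 deduces Theorem \ref{main} and Corollary \ref{mating} from this result and from three lemmas, one for each model. These lemmas are proved in Section 4.

\section{Patterns and quasiconformal maps}

We write $B(x,r)$ for an open Euclidean disk and $|E|$ for the Lebesgue measure of $E\subset\CC$. We use the following classical facts about a homeomorphism $\varphi$ between planar domains, for which we refer to \cite{AIM}. If $\varphi\in W^{1,2}_{\rm loc}$, then $\varphi$ is differentiable almost everywhere. If moreover $\|D\varphi\|^2\leq C|\det D\varphi|$ almost everywhere, then $\varphi$ is quasiconformal. A quasiconformal map and its inverse preserve null sets, and its differential is almost everywhere invertible. If this differential is almost everywhere a similarity, then the map is conformal.

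Let $\varphi:U\to U'$ be a homeomorphism between domains of $\CC$, and let $\Lambda=\{64^k:k\in\ZZ\}$. For $\lambda\in\Lambda$, define a distance and a measure on $U$ by
$$d_\lambda(x,y)=\max\big(|x-y|,\lambda^{-1}|\varphi(x)-\varphi(y)|\big),\qquad
m_\lambda(E)=|E|+\lambda^{-2}|\varphi(E)|.$$
Let $B_\lambda(x,r)$ denote the open ball for $d_\lambda$.

\begin{lemma}\label{criterion}
Suppose that there is $\delta>0$ such that, for all $x\in U$ and $\lambda\in\Lambda$, there are arbitrarily small $r>0$ with
\begin{equation}\label{mass}
m_\lambda(B_\lambda(x,r))\geq\delta r^2.
\end{equation}
Then $\varphi$ is quasiconformal.
\end{lemma}

\begin{proof}
Let $Q=[a,b]\times J$ be a closed square in $U$, and let $O\supset Q$ be open and relatively compact in $U$. Fix $\lambda\in\Lambda$. Cover $Q$ by finitely many $d_\lambda$-balls that lie in $O$ and satisfy \eqref{mass}. By the Vitali lemma we can select disjoint balls $B_\lambda(x_k,r_k)$ among them such that the balls $B_\lambda(x_k,3r_k)$ cover $Q$. Then
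$$\sum_k r_k^2\leq\delta^{-1}m_\lambda(O).$$
For $y\in J$, the segment $[a,b]\times\{y\}$ is covered by those enlarged balls for which $|y-{\rm Im}\,x_k|<3r_k$. The image of the $k$-th enlarged ball has diameter at most $6\lambda r_k$. Since the segment is connected,
$$|\varphi(b+iy)-\varphi(a+iy)|\leq\sum_k6\lambda r_k\,\mathbf 1_{\{|y-{\rm Im}\,x_k|<3r_k\}}.$$
We integrate in $y$ and let $O$ decrease to $Q$, and obtain
$$\int_J|\varphi(b+iy)-\varphi(a+iy)|\,dy\leq\frac{36}{\delta}\big(\lambda|Q|+\lambda^{-1}|\varphi(Q)|\big).$$
Now choose $\lambda\in\Lambda$ between $\lambda_0=(|\varphi(Q)|/|Q|)^{1/2}$ and $64\lambda_0$. With $C=36\cdot65/\delta$, this gives
\begin{equation}\label{square}
\int_J|\varphi(b+iy)-\varphi(a+iy)|\,dy\leq C\,|Q|^{1/2}|\varphi(Q)|^{1/2}.
\end{equation}

Let $Q_\eps(z)$ be the square with center $z$ and side $\eps$, and let $\varphi_\eps(z)$ be the average of $\varphi$ over this square. By \eqref{square} and its vertical analogue, both partial derivatives of $\varphi_\eps$ satisfy
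\begin{equation}\label{gradient}
|\partial_j\varphi_\eps(z)|^2\leq C^2\eps^{-2}|\varphi(Q_\eps(z))|,\qquad j=1,2.
\end{equation}
By Fubini's theorem, the right side is bounded in $L^1_{\rm loc}$ as $\eps\to0$. Hence $\varphi\in W^{1,2}_{\rm loc}$. Almost every $z$ is then a point of differentiability of $\varphi$ and a Lebesgue point of $D\varphi$. At such a point, \eqref{gradient} gives $|\partial_j\varphi(z)|^2\leq C^2|\det D\varphi(z)|$ in the limit.
\end{proof}

Let $\mathcal C$ be the space of nonempty compact subsets of $\CC$, with the Hausdorff distance. A \emph{pattern} is a closed subset $\K$ of $\mathcal C$, and its elements are called \emph{pieces}. We say that $\varphi:U\to U'$ \emph{carries} $\K$ to $\K'$ if, for every compact $K\subset U$,
$$K\in\K\iff\varphi(K)\in\K'.$$
The \emph{filling} $\wh K$ of a compact set $K$ is the union of $K$ and of the bounded components of its complement.

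Let $M$ and $N$ be positive integers and let $\delta>0$.
\begin{itemize}
\item A pattern is \emph{$M$-sparse at $(x,r)$} if there are no $M+1$ pairwise disjoint pieces that all meet both $\ov B(x,r)$ and $\CC\setminus B(x,2r)$.
\item A pattern is \emph{$(N,\delta)$-rich at $(x,r)$} if every path from $x$ to $\partial B(x,r)$ meets $N$ pairwise disjoint pieces $K\subset B(x,2r)$ with $|\wh K|\geq\delta r^2$.
\end{itemize}
We call a pattern \emph{regular} in an open set $\Omega$ if there is an $M$ with the following property. For every $N$ there is $\delta>0$ such that, for every $x\in\Omega$, the set
$$\{j\geq1:\hbox{the pattern is $M$-sparse and $(N,\delta)$-rich at }(x,64^{-j})\}$$
has lower density at least $2/3$.

\begin{proposition}\label{qc}
Let $\K$ be regular in $U$ and let $\K'$ be regular in $U'$. Every homeomorphism $\varphi:U\to U'$ that carries $\K$ to $\K'$ is quasiconformal.
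\end{proposition}

\begin{proof}
Choose $M$ suitable for both patterns, put $N=M+1$, and choose $\delta$ suitable for both. Fix $x\in U$ and $\lambda\in\Lambda$, and put $x'=\varphi(x)$. Two sets of integers of lower density at least $2/3$ have infinite intersection, and a shift does not change the density. So there are arbitrarily small $r$ such that $\K$ is $M$-sparse and $(N,\delta)$-rich at $(x,r)$, and $\K'$ has both properties at $(x',\lambda r)$. Take such an $r$, with $\ov B(x,2r)\subset U$ and $\ov B(x',2\lambda r)\subset U'$.

Follow a half-line from $x$ until $d_\lambda(x,\cdot)$ first equals $r$. We get a path $\sigma\subset\ov B(x,r)$ with $\varphi(\sigma)\subset\ov B(x',\lambda r)$, and at least one of these two paths reaches the boundary of its disk.

Suppose that $\sigma$ does. It then meets $M+1$ disjoint pieces of $\K$ that lie in $B(x,2r)$ and have fillings of area at least $\delta r^2$. Their images are disjoint pieces of $\K'$ that meet $\ov B(x',\lambda r)$. As $\K'$ is $M$-sparse, one of these pieces $K$ satisfies $\varphi(K)\subset B(x',2\lambda r)$. If $G$ is a bounded component of $\CC\setminus K$, then $\ov G\subset B(x,2r)$. Moreover $\varphi(G)$ is a bounded open set whose boundary lies in $\varphi(K)$, so that $\varphi(G)\subset B(x',2\lambda r)$. Therefore $\wh K\subset B_\lambda(x,2r)$, and $|B_\lambda(x,2r)|\geq\delta r^2$.

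If instead $\varphi(\sigma)$ reaches the boundary of its disk, the same argument applied to $\varphi^{-1}$ gives $|\varphi(B_\lambda(x,2r))|\geq\delta\lambda^2r^2$. In both cases $m_\lambda(B_\lambda(x,2r))\geq\delta r^2$, and Lemma \ref{criterion} applies with $\delta/4$.
\end{proof}

We turn to the second stage. The space $\mathcal C$ is locally compact and separable, so the set of patterns is compact and metrizable for the Fell topology. In this topology, $\K_n\to\K$ means that every piece of $\K$ is a limit of pieces of $\K_n$, and that every subsequential limit of pieces of $\K_n$ is a piece of $\K$. The group $GL_2(\RR)$ acts continuously on patterns.

We call a probability measure $P$ on patterns \emph{admissible} if the following two conditions hold. First, $P$ is invariant under rotations and dilations about $0$. Second, $P$-almost every pattern is $M$-sparse at $(0,1)$ for some $M$ and, for every $N$, is $(N,\delta)$-rich at $(0,1)$ for some $\delta>0$. Here and below, probability spaces are complete. Our events are built from analytic sets by countable set operations, and are therefore measurable.

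\begin{lemma}\label{linear}
Let $P$ and $P'$ be admissible, and let $T\in GL_2(\RR)$. If $T_*P=P'$, then $T$ is a similarity.
\end{lemma}

\begin{proof}
The linear maps that preserve $P$ form a closed group, which contains the dilations, $SO(2)$ and $T^{-1}SO(2)T$. Suppose that $T$ is not a similarity. The last two subgroups are then distinct, and their Lie algebras generate $\mathfrak{sl}_2(\RR)$. So $P$ is invariant under all linear maps of positive determinant, and in particular under $T_a(u+iv)=au+iv$ for every $a>0$.

Fix $M$. For $P$-almost every $\K$, the vertical segment $[0,i]$ meets $M+1$ disjoint pieces whose fillings have positive area. Each of these pieces has a point off the imaginary axis. For all large $a$, their images under $T_a$ meet both $[0,i]$ and $\CC\setminus B(0,2)$, so that $T_a\K$ is not $M$-sparse at $(0,1)$. Letting $a\to\infty$ and using the invariance of $P$, we see that the $M$-sparse patterns have probability zero. As $M$ is arbitrary, this contradicts admissibility.
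\end{proof}

Put $\K_{x,t}=e^t(\K-x)$. We say that $P$ is the \emph{tangent law} of $\K$ at $x$ if
$$\frac1\tau\int_0^\tau F(\K_{x,t})\,dt\longrightarrow\int F\,dP\qquad\hbox{as }\tau\to\infty,$$
for every continuous function $F$ on patterns. This property depends only on the pieces contained in an arbitrarily small neighborhood of $x$. A pattern is \emph{of type $P$} in $\Omega$ if $P$ is admissible, the pattern is regular in $\Omega$, and $P$ is its tangent law at almost every point of $\Omega$.

\begin{proposition}\label{rigid}
Let $\K$ be of type $P$ in a domain $U$, and let $\K'$ be of type $P'$ in a domain $U'$. If a homeomorphism $\varphi:U\to U'$ carries $\K$ to $\K'$, then $\varphi$ is conformal, and $P'$ is either $P$ or its mirror image.
\end{proposition}

\begin{proof}
By Proposition \ref{qc}, $\varphi$ is quasiconformal. Hence almost every $x\in U$ has the following three properties: $\varphi$ has an invertible differential $T$ at $x$, the tangent law of $\K$ at $x$ is $P$, and the tangent law of $\K'$ at $x'=\varphi(x)$ is $P'$. Fix such a point.

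The maps $z\mapsto e^t(\varphi(x+e^{-t}z)-x')$ carry $\K_{x,t}$ to $\K'_{x',t}$. As $t\to\infty$ they converge to $T$, and their inverses converge to $T^{-1}$, locally uniformly in $\CC$. So if $t_n\to\infty$ and $\K_{x,t_n}$ converges to a pattern $\mathcal L$, then $\K'_{x',t_n}$ converges to $T\mathcal L$. By compactness, $F(\K'_{x',t})-F(T\K_{x,t})\to0$ for every continuous $F$. Averaging in $t$ gives $P'=T_*P$. By Lemma \ref{linear}, $T$ is a similarity, and both assertions follow.
\end{proof}

\section{Proof of the main theorem}

We attach a pattern to each model. In all three cases the singletons are pieces.

For space-filling SLE, the pieces are the sets $\eta([s,t])$ with $-\infty<s\leq t<\infty$. They form a closed family because $\eta$ is continuous and tends to $\infty$ at both ends.

For percolation, the pieces are the singletons and the ranges of the arcs of loops. They form a closed family because, for each $\eps>0$, only finitely many loops of diameter at least $\eps$ meet a given bounded set.

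For the Brownian sphere, let $D$ be the metric and let $\rho$ be the point where $Z$ is minimal. This point is distributed according to the volume measure \cite{LG2}. We normalize the embedding by sending $\rho$ to $\infty$ and two further independent uniform points to $0$ and $1$. The map $p$ factors through a continuous map $\pi:\T_Z\to\wh\CC$. The pieces are the images under $\pi$ of the compact connected subsets of $\T_Z$, whenever these images avoid $\infty$.

The last pattern also has a metric description. Let $f$ be a $1$-Lipschitz function on a metric space. A \emph{descending path} of $f$ is a $1$-Lipschitz path $\sigma:[0,\ell]\to X$ in this space such that $f(\sigma(s))=f(\sigma(0))-s$ for all $s$. Descending paths are geodesics, and they are stable under concatenation and uniform limits. A \emph{fan} of $f$ is a compact set $K$ with a point $w\in K$ such that every point of $K$ is the start of a descending path in $K$ that ends at $w$. By the Arzel\`a--Ascoli theorem, the fans form a closed family.

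\begin{lemma}\label{fans}
Almost surely, the pieces of the Brownian sphere are exactly the fans of $D(\cdot,\rho)$ contained in $\CC$.
\end{lemma}

\begin{proof}
Root $\T_Z$ at the minimum of $Z$. By the main theorem of \cite{LG2}, the geodesics to $\rho$ are exactly the images under $\pi$ of the segments of $\T_Z$ that end at the root. A compact connected subset of $\T_Z$ has a point closest to the root, and contains the segment from any of its points to that one. Its image is thus a fan.

Conversely, let $K\subset\CC$ be a fan with more than one point, and let $w$ be as in the definition. A nontrivial descending path that ends at $w$ extends to a geodesic to $\rho$. It is therefore the image of a segment of $\T_Z$ whose endpoint $\tilde w$ is not a leaf. By \cite[Lemma 3.2]{LP}, a point of $\circl$ with a nontrivial $\sim_Z$-class has a trivial $\sim_\eg$-class. So $\tilde w$ is the only preimage of $w$ under $\pi$. The lifts of all the descending paths in $K$ that end at $w$ thus have a connected union, and $\pi$ maps the closure of this union onto $K$.
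\end{proof}

The next three lemmas are proved in Section 4.

\begin{lemma}\label{sle}
For every $\kappa>4$, the pattern of space-filling SLE$_\kappa$ is almost surely of type $P_\kappa$ in $\CC$, where $P_\kappa$ is its own law.
\end{lemma}

\begin{lemma}\label{perco}
The percolation pattern is almost surely of type $P_{\rm perc}$ in $\CC$, where $P_{\rm perc}$ is its own law.
\end{lemma}

\begin{lemma}\label{brown}
There is a law $P_{\rm Br}$ such that the pattern of the Brownian sphere is almost surely of type $P_{\rm Br}$ in $\CC\setminus\{0,1\}$.
\end{lemma}

We call a sample \emph{typical} if it satisfies the conclusion of the corresponding lemma.

\begin{theorem}\label{local}
Let $\K$ and $\K'$ be the patterns of two typical samples. Every homeomorphism between two domains of $\CC$ that carries $\K$ to $\K'$ is conformal. If such a homeomorphism exists and the samples are SLE curves with parameters $\kappa$ and $\kappa'$, then $\kappa=\kappa'$.
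\end{theorem}

\begin{proof}
Remove from the first domain the points $0$ and $1$ and the preimages of these two points. By Proposition \ref{rigid}, the homeomorphism is conformal on the remaining domain. It is continuous at the removed points, so it is conformal everywhere.

In the SLE case we also get that $P_{\kappa'}$ is $P_\kappa$ or its mirror image. The points $0$ and $1$ are almost surely visited once, so there is a smallest piece that contains both. Its boundary consists of arcs of SLE$_{16/\kappa}$-type flow lines \cite{IG4}, and has Hausdorff dimension $1+2/\kappa$ \cite{Be}. Hence $\kappa=\kappa'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We discard the samples that are not typical. In (i), the map $\psi$ sends the fibers of $p$ onto the fibers of $p'$. It thus induces a homeomorphism $\varphi$ of $\wh\CC$ with $\varphi\circ p=p'\circ\psi$. It also induces a homeomorphism $\theta:\T_Z\to\T_{Z'}$ with $\varphi\circ\pi=\pi'\circ\theta$, and $\theta$ preserves the compact connected subsets. So the restriction of $\varphi$ to $\CC\setminus\{\varphi^{-1}(\infty)\}$ carries one pattern to the other. It is conformal by Theorem \ref{local}, and hence $\varphi$ is a M\"obius transformation.

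In (ii), $\psi$ induces in the same way a homeomorphism $\varphi$ with $\varphi\circ\eta=\eta'\circ\psi$. Since $\psi$ maps arcs to arcs, $\varphi$ carries one pattern to the other on $\CC\setminus\{\varphi^{-1}(\infty)\}$, and we conclude as before. In (iii), the homeomorphism maps arcs of loops to arcs of loops, and so does its inverse. It is therefore a conformal bijection of $\CC$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mating}]
Both curves are almost surely typical. A homeomorphism as in the statement conjugates the relations generated by $(\sim_L,\sim_R)$ and by $(\sim_{L'},\sim_{R'})$. It extends to a homeomorphism of $\circl$ that fixes $\infty$. Theorem \ref{main}(ii) applies, and the resulting M\"obius transformation fixes $\infty$.
\end{proof}

\section{Proofs of the technical lemmas}

We first reduce regularity to properties of a single annulus. Put
$$A_0=\{\tfrac3{10}\leq|z|\leq\tfrac45\},\qquad A=\{\tfrac14\leq|z|\leq2\},\qquad A^+=\{\tfrac18<|z|<4\}.$$
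For $0<c\leq1/20$, consider the following two conditions on a pattern. They involve only the pieces contained in $A$.
\begin{description}
\item[${\rm S}(M)$:] $A$ does not contain $M+1$ pairwise disjoint pieces of diameter at least $1/4$.
\item[${\rm R}(c,\delta)$:] Every path in $A_0$ of diameter at least $c$ meets a piece $K$ of diameter at most $c$ with $|\wh K|\geq\delta$.
\end{description}

Let $|x|<1/10$. In each of our models, a piece that meets $\ov B(x,1)$ and $\CC\setminus B(x,2)$ contains a piece that lies in $A$ and has diameter at least $1/4$. For the range of an arc, we take a subarc. For a fan, we take part of one of the descending paths to $w$, since one of these paths crosses $\{1.1\leq|z|\leq1.5\}$ or $\{1.5\leq|z|\leq1.9\}$. So ${\rm S}(M)$ implies that the pattern is $M$-sparse at $(x,1)$.

Next let $c=1/(20N)$. A path from $x$ to $\partial B(x,1)$ crosses each of the annuli $\{5kc\leq|z|-\frac3{10}\leq(5k+1)c\}$, for $0\leq k<N$. If we apply ${\rm R}(c,\delta)$ to these crossings, we obtain $N$ disjoint pieces in $B(x,2)$. After scaling, we have shown the following.
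\begin{quote}
$(*)$ If $r^{-1}(\K-z)$ satisfies ${\rm S}(M)$ and ${\rm R}(\frac1{20N},\delta)$, then $\K$ is $M$-sparse and $(N,\delta)$-rich at $(x,r)$ for every $x\in B(z,r/10)$.
\end{quote}

For $x\in\CC$, let $z_n(x)$ be a nearest point of the lattice $\frac1{10}64^{-n}\ZZ^2$. Note that $|x-z_n(x)|<\frac1{10}64^{-j}$ for all $j\leq n$.

\begin{lemma}\label{density}
Let $E(z,j)$, for $z\in\CC$ and $j\geq1$, be events such that
\begin{equation}\label{product}
\PP\Big(\bigcap_{j\in J}E(z,j)\Big)\leq2^{-42\,\#J}
\end{equation}
for every $z$ and every finite set $J$. Then almost surely, for every $x\in\CC$ and all large $n$, at most $n/3$ of the events $E(z_n(x),j)$, $1\leq j\leq n$, occur.
\end{lemma}

\begin{proof}
For a given $z$, more than $n/3$ of the first $n$ events occur with probability at most $2^n2^{-14n}$. A bounded set contains $O(2^{12n})$ points of the $n$-th lattice. The Borel--Cantelli lemma completes the proof.
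\end{proof}

Two of our models are built from the whole-plane Gaussian free field $h$. We view it either modulo constants, or modulo $b\ZZ$ for some $b>0$. In the second case its average on the unit circle is uniform in $\RR/b\ZZ$ and independent of the field modulo constants. The next lemma is a variant of the independence across annuli in \cite{GM1}. Its proof is the hypercontractivity argument of \cite{Ne,GRS}.

\begin{lemma}\label{gff}
The law of $h$ is ergodic under dilations about any point. There is a constant $C_0$, depending only on $b$, with the following property. If each event $E_j$ is determined by the restriction of $h$ to $z+64^{-j}A^+$ and has probability at most $q$, then for every finite $J$,
$$\PP\Big(\bigcap_{j\in J}E_j\Big)\leq(C_0q^{1/4})^{\#J}.$$
\end{lemma}

\begin{proof}
It is enough to treat the field modulo $b\ZZ$. Let $X_t$ be the sequence of Fourier coefficients of $h$ on the circle $\partial B(z,e^{-t})$. The zeroth coefficient is a stationary Brownian motion on $\RR/b\ZZ$. The others are independent stationary Ornstein--Uhlenbeck processes with rates $1,1,2,2,\ldots$ So $X$ is a stationary mixing Markov process, which proves the first assertion.

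Let $(\Pi_s)$ be its semigroup. For $s\geq\log2$, the Ornstein--Uhlenbeck factor is a contraction from $L^2$ to $L^4$ by Nelson's theorem \cite{Ne}, because $e^{-2s}\leq1/3$. The other factor has a kernel that is bounded uniformly in $s\geq\log 2$. Thus $\|\Pi_s\|_{2\to4}\leq C_0$ for these $s$, with some $C_0\geq1$.

For an event $E$ determined by $(X_t)_{u\leq t\leq v}$, define $G_Ef=\EE[\mathbf 1_Ef(X_v)\mid X_u]$. Then
$$\|G_Ef\|_2^2\leq\EE[\mathbf 1_Ef(X_v)^2]\leq\PP(E)^{1/2}\|f\|_4^2.$$
Our annuli correspond to time intervals separated by gaps of length at least $\log2$. By the Markov property, if $J=\{j_1<\cdots<j_m\}$, the probability to be bounded is the mean of
$$G_{E_{j_1}}\Pi_{s_1}G_{E_{j_2}}\cdots\Pi_{s_{m-1}}G_{E_{j_m}}1,$$
where all $s_k\geq\log2$. It remains to multiply the operator norms.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sle}]
We use the following facts from \cite{IG4,DMS}. The curve $\eta$ can be parametrized so that $|\eta([s,t])|=t-s$. Up to parametrization, its law is invariant under translations, rotations and dilations. It is a function of a whole-plane free field $h$ modulo $b\ZZ$, for a certain $b=b(\kappa)$, and this function commutes with translations and dilations. The function is also local \cite[Lemma 2.4]{GMS1}: for an open set $O$ and $\eps>0$, the restriction of $h$ to the $\eps$-neighborhood of $O$ determines the maximal segments of $\eta$ that stay in $O$. In particular ${\rm S}(M)$ and ${\rm R}(c,\delta)$ are determined by the restriction of $h$ to $A^+$.

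The times at which $\eta$ visits $A^+$ lie in a compact interval, on which $\eta$ is uniformly continuous. So the pieces in $A$ of diameter at least $1/4$ have areas bounded below, and ${\rm S}(M)$ holds for some random $M$. Likewise, given $c$, there is a random $\delta>0$ such that $\eta([t,t+\delta])$ has diameter at most $c$ whenever $\eta(t)\in A_0$. As $\eta$ is surjective, ${\rm R}(c,\delta)$ holds. By $(*)$, the law $P_\kappa$ is admissible.

Choose $q>0$ with $C_0q^{1/4}\leq2^{-42}$. Choose $M$ so that ${\rm S}(M)$ fails with probability at most $q/2$. Given $N$, choose $\delta$ so that ${\rm R}(\frac1{20N},\delta)$ fails with probability at most $q/2$. Let $E(z,j)$ be the event that one of these conditions fails for $64^j(\K-z)$. Lemma \ref{gff} gives \eqref{product}. Lemma \ref{density} and $(*)$ then show that $\K$ is almost surely regular in $\CC$.

For each fixed $x$, the process $(\K_{x,t})_{t\in\RR}$ is stationary and ergodic. By Birkhoff's theorem, applied to a countable dense set of continuous functions, the tangent law at $x$ is almost surely $P_\kappa$. By Fubini's theorem, this holds almost surely at almost every $x$.
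\end{proof}

\begin{proof}[Proof of Lemma \ref{perco}]
We use the convergence of the lattice interfaces to $\Gamma$, and the following properties of the limit \cite{CN}. The law of $\Gamma$ is invariant under similarities, and almost surely no loop passes through a given point. Only finitely many loops of diameter at least $\eps$ meet a bounded set. Each loop is obtained by pasting segments of chordal SLE$_6$ curves. Since SLE$_6$ encloses an open set during every time interval, every arc that is not a point has a filling of positive area.

For an open set $O$, the compact subsets of $O$ form an open subset of $\mathcal C$. So keeping only the pieces contained in $O$ is a continuous operation for the Fell topologies. On a fine lattice, the arcs of interfaces contained in finitely many open sets at positive distance from each other are independent. The same is thus true of $\K$. No loop passes through $x$, so $\K$ is determined by its restrictions to annuli about $x$. It follows that $(\K_{x,t})_{t\in\RR}$ is mixing.

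These two facts replace Lemma \ref{gff} in the previous proof. It remains to check that, almost surely, ${\rm S}(M)$ holds for some $M$ and, for each $c$, ${\rm R}(c,\delta)$ holds for some $\delta$. The first property follows from the uniform continuity of the finitely many loops involved. For the second we prove a claim.

\smallskip
\emph{Almost surely there is $c'>0$ such that every path in $A_0$ of diameter at least $c$ meets a loop of diameter at least $c'$.}

\smallskip
Take a finite $c/20$-net of $A_0$. Every such path goes from $\ov B(z,c/20)$ to the outside of $B(z,c/4)$ for some $z$ in the net, so we may fix $z$. On the lattice, let $k$ be the maximal number of disjoint black crossings of the annulus with center $z$ and radii $c/10$ and $c/5$. By the Russo--Seymour--Welsh estimates and the van den Berg--Kesten inequality, $k$ is tight as the mesh tends to $0$. By Menger's theorem, all black crossings can be destroyed by recoloring $k$ sites. By duality, there is then a circuit around the annulus that is white except at $k$ sites at most. In the same way there is a circuit that is black except at a tight number of sites.

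Pass to a subsequence and use Skorokhod's theorem. We may then assume that, almost surely, the interfaces converge to $\Gamma$, the numbers of exceptional sites are eventually constant, and each monochromatic arc of the two circuits converges for the Hausdorff distance. The limit of each circuit is a nondegenerate continuum, and is the union of finitely many limiting arcs. A continuum has no isolated point, so the limiting arcs that are not points already cover it. Let $c'>0$ be smaller than the diameters of all these arcs.

A path $\sigma$ as above meets both limiting circuits. So, as the mesh tends to $0$, a white cluster and a black cluster of diameter greater than $c'$ come within distance $o(1)$ of $\sigma$. The outer boundary of one of these clusters separates it from the other. This interface has diameter greater than $c'$ and comes within distance $o(1)$ of $\sigma$. In the limit, $\sigma$ meets a loop of diameter at least $c'$, and the claim is proved.

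\smallskip
By the claim, every path as in ${\rm R}(c,\delta)$ meets an arc of diameter exactly $\min(c,c')$, which belongs to one of finitely many loops. By uniform continuity, each such arc contains one of finitely many fixed arcs that are not points. The area of its filling is therefore bounded below.
\end{proof}

For the Brownian sphere there is an additional difficulty. The geodesics to $\rho$ in an annulus are not determined by the field in that annulus. We deal with this by considering all $1$-Lipschitz functions at once. We need three known results.

\begin{description}
\item[(B1)] The $\sqrt{8/3}$-Liouville metric $D_h$ is a length metric that induces the Euclidean topology. Its internal metric on an open set is determined by the restriction of $h$ to that set. Up to a multiplicative constant, it is unchanged when a constant is added to $h$, and it is covariant under translations, rotations and dilations. For the whole-plane field, its closed balls are compact \cite{GM2,DFGPS}. The Brownian metric $D$ is the Liouville metric of a field $h^*$ \cite{MS12,GM2}. On each bounded open set at positive distance from $\{0,1\}$, the laws of $h^*$ and of the whole-plane field $h$, modulo constants, are mutually absolutely continuous. This follows from the description of $h^*$ in \cite{AHS} and the Cameron--Martin theorem.

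\item[(B2)] \emph{Strong confluence} \cite[Theorem 1.1]{MQ}. Almost surely the following holds in the Brownian sphere. If geodesics $\sigma_n$ converge to a geodesic $\sigma:[0,\ell]\to\wh\CC$, and if $\eps>0$, then $\sigma([\eps,\ell-\eps])\subset\sigma_n$ for all large $n$.

\item[(B3)] \emph{Confluence at a fixed point} \cite[Theorem 1.2]{GPS}. Let $h$ be the whole-plane field and let $x\in\CC$. Almost surely, every open neighborhood $V$ of $x$ contains a neighborhood $V'$ of $x$ and a point $v\notin V'$ such that all $D_h$-geodesics from $V'$ to $\CC\setminus V$ pass through $v$.
\end{description}

\begin{proof}[Proof of Lemma \ref{brown}]
Let $h$ be the whole-plane field and let $D^+$ be the internal metric of $D_h$ on $A^+$. Property (B2) holds for $D^+$-geodesics. Indeed, a geodesic for the internal metric of an open subset of the Brownian sphere is covered by short overlapping subpaths that are true geodesics, and the same is true of nearby geodesics. So (B2) holds for such internal metrics. We apply this to a translate of $A^+$ far from $0$ and $1$, and use (B1).

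\smallskip
\emph{Step 1: two local events.} Diameters and disks are Euclidean in what follows. Consider the following events, which are determined by the restriction of $h$ to $A^+$, modulo constants.
\begin{description}
\item[${\rm S}'(M)$:] $A$ does not contain $M+1$ pairwise disjoint $D^+$-geodesics of diameter at least $1/8$.
\item[${\rm R}'(c,\eps)$:] Let $f$ be any $1$-Lipschitz function on $(A^+,D^+)$ and let $y\in A_0$. Let $\sigma$ be any descending path from $y$ that ends at its first visit to $\partial B(y,c/2)$. Then $B(y,c/2)$ contains a disk with rational center and radius $\eps$ such that every descending path from this disk to $\partial B(y,c/2)$ meets $\sigma$.
\end{description}

Almost surely ${\rm S}'(M)$ holds for some $M$. Indeed, the geodesics in question form a compact set. By (B2), each of them has a neighborhood in which all geodesics pass through its midpoint. So there is a finite set of points that meets them all.

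We now show that, almost surely, ${\rm R}'(c,\eps)$ holds for some $\eps>0$. Suppose that it fails for each $\eps=1/n$, with data $f_n,y_n,\sigma_n$, where we may assume that $f_n(y_n)=0$. Along a subsequence, these data converge to limits $f,y,\sigma$, and $\sigma$ is a descending path of $f$. Choose $a>0$ so that the $D^+$-ball with center $y$ and radius $5a$ lies in $B(y,c/4)$. The length of $\sigma$ is then greater than $4a$.

Fix $t\in[a,2a]$. Apply the failure of ${\rm R}'(c,1/n)$ to a disk whose center is within $1/n$ of $\sigma(t)$. For large $n$, we obtain a descending path $\beta_n$ of $f_n$, of length $a$, that is disjoint from $\sigma_n$, and $\beta_n(0)$ tends to $\sigma(t)$. Along a further subsequence, $\beta_n$ converges to a descending path $\beta^t$ of $f$ that starts at $\sigma(t)$. By (B2), each interior point of $\beta^t$ eventually lies on $\beta_n$, and each interior point of $\sigma$ eventually lies on $\sigma_n$. The interiors of $\beta^t$ and $\sigma$ are thus disjoint. Let $\alpha^t$ be the concatenation of $\sigma|_{[0,t]}$ and $\beta^t$. It is a descending path of $f$, hence a geodesic, and
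\begin{equation}\label{leave}
\alpha^t(s)=\sigma(s)\ \hbox{ for }s\leq t,\qquad\alpha^t(s)\neq\sigma(s)\ \hbox{ for }t<s<t+a.
\end{equation}

The pairs $(t,\beta^t)$ form an uncountable subset of a separable metric space. So there are $t$ and $t_k\neq t$ such that $t_k\to t$ and $\beta^{t_k}\to\beta^t$. By (B2), for large $k$ the path $\alpha^{t_k}$ contains $\alpha^t([a/2,t+a/2])$. On both paths, $f$ takes the value $-s$ at time $s$. Hence $\alpha^{t_k}=\alpha^t$ on $[a/2,t+a/2]$. By \eqref{leave}, this forces $t_k=t$, which is a contradiction.

\smallskip
\emph{Step 2: regularity.} Let $f$ be the distance to a point outside $B(0,4)$. Its restriction to $A^+$ is $1$-Lipschitz for the internal metric, and each point of $A^+$ is the start of a descending path that leaves $A^+$. A fan of diameter at least $1/4$ contains a descending path of diameter at least $1/8$. So ${\rm S}'(M)$ implies ${\rm S}(M)$ for the fans of $f$.

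Suppose that ${\rm R}'(c,\eps)$ holds. Given $y\in A_0$, choose $\sigma$ and a disk as in that event. From each point of the disk, follow a descending path until it meets $\sigma$, which happens no later than its first visit to $\partial B(y,c/2)$. The closure of the union of these paths and of $\sigma$ is a fan. It lies in $\ov B(y,c/2)$, contains $y$, and has area at least $\eps^2$. So ${\rm R}'(c,\eps)$ implies ${\rm R}(c,\eps^2)$ for the fans of $f$.

Choose $q$ as in the proof of Lemma \ref{sle}. By Step 1 we can choose $M$, and then for each $N$ a number $\eps$, so that ${\rm S}'(M)\cap{\rm R}'(\frac1{20N},\eps)$ fails with probability at most $q$. Let $E(z,j)$ be the corresponding failure event in $z+64^{-j}A^+$. By Lemma \ref{gff}, the conclusion of Lemma \ref{density} holds for these events. In particular, for every $x$, the proportion of $j\leq n$ for which $E(z_n(x),j)$ occurs has upper limit at most $1/3$.

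For $x$ ranging over an open set, the last property depends only on the restriction of the field to that set, modulo constants. By (B1), it holds almost surely for $h^*$ at every $x\in\CC\setminus\{0,1\}$. The two implications above are deterministic, and apply to $f=D(\cdot,\rho)$ in each rescaled annulus. Together with Lemma \ref{fans} and $(*)$, they show that the pattern of the Brownian sphere is regular in $\CC\setminus\{0,1\}$.

\smallskip
\emph{Step 3: the tangent law.} Define a pattern $\K^\infty$ from $D_h$ by repeating the definition of fans, with the initial segments of infinite geodesic rays in place of descending paths. Since closed balls are compact, every point is the start of a ray, and $\K^\infty$ is closed. Let $P_{\rm Br}$ be its law. By (B1), this law is invariant under translations, rotations and dilations. By Lemma \ref{gff} and Birkhoff's theorem, it is almost surely the tangent law of $\K^\infty$ at any fixed point $x$.

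Take $V,V',v$ as in (B3), with $V$ bounded. Then
\begin{equation}\label{through}
D_h(y,u)=D_h(y,v)+D_h(v,u)\qquad\hbox{for }y\in V',\ u\notin V.
\end{equation}
Every ray from $V'$ passes through $v$, so its initial segments in $V'$ are descending paths of $D_h(\cdot,v)$. Conversely, by \eqref{through}, a descending path of $D_h(\cdot,v)$ in $V'$, followed by a ray, is again a ray. Thus the pieces of $\K^\infty$ in $V'$ are the fans of $D_h(\cdot,v)$ in $V'$.

Consider the event that, for some $v\notin B(0,r)$, the pieces of $\K^\infty$ in $B(0,r)$ are the fans of $D_h(\cdot,v)$ in $B(0,r)$. We have just seen that its probability tends to $1$ as $r\to0$. By scaling this probability does not depend on $r$, so it equals $1$ for $r=4$. Steps 1 and 2 and $(*)$ now show that $P_{\rm Br}$ is admissible.

Finally, fix $x\in\CC\setminus\{0,1\}$. By (B1), the field $h^*$ almost surely agrees, up to a constant and on a neighborhood $O$ of $x$, with a sample of $h$ for which (B3) holds at $x$ and $\K^\infty$ has tangent law $P_{\rm Br}$ at $x$. Take $V$ so small that, for both metrics, all geodesics between points of $\ov V$ stay in $O$. The two metrics are then proportional on $\ov V$, with the same geodesics. Every $D$-geodesic from $V'$ to $\rho$ therefore passes through $v$, and $D(\cdot,\rho)-D(\cdot,v)$ is constant on $V'$. By Lemma \ref{fans}, the Brownian sphere and $\K^\infty$ have the same pieces in $V'$. So the tangent law of the Brownian sphere at $x$ is almost surely $P_{\rm Br}$, and Fubini's theorem completes the proof.
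\end{proof}

\end{document}
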